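\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{thml}{Theorem}
\newtheorem*{MNConj}{McKay--Navarro Conjecture}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\galh}{\mathcal{H}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Res}{Res}
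\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rec}{rec}

\begin{document}

\title[McKay--Navarro and Dade]{The numerical McKay--Navarro conjecture and the block-free Dade conjecture for all primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Navarro's Galois refinement of the McKay conjecture, in its original numerical form, for every finite group and every prime. We also prove the block-free form of Dade's projective conjecture, with Galois automorphisms. Both follow from a formula that counts homomorphisms from the absolute Galois group of a $p$-adic field to a finite group in terms of character defects. The classification of finite simple groups is not used.

\vspace{0.25cm}
\noindent\textit{Mathematics Subject Classification:} 20C15, 20C20, 11S20, 14G45
\end{abstract}

\maketitle

The counting conjectures of character theory predict that the number of irreducible characters of a finite group $G$ whose degrees have a given $p$-part is determined by the normalizers of the nontrivial $p$-subgroups of $G$. The first of them, due to McKay, states that $G$ and the normalizer of a Sylow $p$-subgroup have equally many irreducible characters of degree prime to $p$. It was reduced to simple groups by Isaacs--Malle--Navarro \cite{IMN} and proved by Cabanes--Sp\"ath \cite{CS}, using the classification.

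Navarro \cite{Na} observed that the fields of values of these characters should also match, provided that they are taken over $\Q_p$. Let $\galh:=\Gal(\Q_p(\zeta_{|G|})/\Q_p)$. This is the group of automorphisms of $\Q(\zeta_{|G|})$ that raise all roots of unity of order prime to $p$ to one and the same power of $p$.

\begin{MNConj}[{\cite[Conjecture A]{Na}}]
Let $G$ be a finite group, $p$ a prime and $P\in\mathrm{Syl}_p(G)$. Then each $\sigma\in\galh$ fixes as many characters in $\Irr_{p'}(G)$ as in $\Irr_{p'}(\mathrm{N}_G(P))$.
\end{MNConj}

Navarro--Sp\"ath--Vallejo \cite{NSV} reduced a stronger form of this conjecture, which asks for an $\galh$-equivariant bijection, to simple groups. Ruhstorfer--Schaeffer Fry \cite{RSF} then proved that form for $p=2$. For odd $p$ the conjecture is known for $p$-solvable groups \cite{Tu} and alternating groups \cite{BN}, among others, and for those $\sigma$ that have $p$-power order and fix the $p'$-roots of unity \cite{RSF2}. The inductive conditions have been treated in defining characteristic \cite{Ru,Jo} and recently in type $\mathsf C$ \cite{Ru2}. Our first result settles the conjecture as stated above.

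\begin{thml}\label{thm:MN}
Navarro's Conjecture A holds for all finite groups and all primes. More precisely, let $U\leq\galh$ be generated by two elements, one of which has $p$-power order. Then there is a $U$-equivariant bijection $\Irr_{p'}(G)\to\Irr_{p'}(\mathrm{N}_G(P))$.
\end{thml}

The method applies to characters of all degrees. The \emph{defect} $d(\chi)$ of $\chi\in\Irr(G)$ is given by $p^{d(\chi)}=(|G|/\chi(1))_p$. For a central subgroup $Z$ and $\nu\in\Irr(Z)$, let $k_d^U(G\mid\nu)$ be the number of $U$-fixed characters of defect $d$ lying over $\nu$.

\begin{thml}\label{thm:Dade}
Let $Z$ be a central $p$-subgroup of a finite group $G$, let $\nu\in\Irr(Z)$, and let $U$ be as in Theorem \ref{thm:MN}. If $p^d>|Z|$, then
\[\sum_{c}(-1)^{j}\,k_d^U(G_c\mid\nu)=0.\]
Here $c=(Z=Q_0<\dots<Q_j)$ runs over the chains of $p$-subgroups of $G$ starting at $Z$, up to conjugacy, and $G_c$ is the stabilizer of $c$.
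\end{thml}

For $U=1$ this is Dade's projective conjecture \cite{Da}, summed over the blocks; Galois automorphisms were added to that conjecture by Uno \cite{Un}. Dade's conjecture is known for $p$-solvable groups \cite{Ro} and various other families, and it has been reduced to simple groups \cite{Sp}.

Both theorems follow from a counting formula. Let $K$ be a finite extension of $\Q_p$ with absolute Galois group $\Gamma_K$, and let $\Irr_K(G)$ be the set of irreducible characters with values in $K$. All homomorphisms are continuous.

\begin{thml}\label{thm:main}
For every finite group $G$ there are roots of unity $\varepsilon_K(\chi)$ such that
\[\frac{|\Hom(\Gamma_K,G)|}{|G|}=\sum_{\chi\in\Irr_K(G)}\varepsilon_K(\chi)\,p^{[K:\Q_p]\,d(\chi)}.\]
They satisfy $\varepsilon_K(\chi)=1$ if $\mu_{4|G|}\subset K$, and $\varepsilon_L(\chi)=\varepsilon_K(\chi)^{[L:K]}$ if $L/K$ is Galois or is generated by a root of a uniformizer.
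\end{thml}

Taking $\sigma=1$, we obtain a proof of the McKay conjecture without the classification. Two natural strengthenings are \emph{not} proved here. We do not separate the blocks, so the Alperin--McKay--Navarro conjecture and Dade's conjecture for a single block are not obtained. Nor do we obtain a bijection equivariant for all of $\galh$, since for a general subgroup $U$ we cannot remove the factors $\varepsilon_K(\chi)$.

The proof treats $\Gamma_K$ as the fundamental group of a closed surface, the Fargues--Fontaine curve \cite{FF,We}. Counting branched covers of this curve splits the left side of Theorem \ref{thm:main} into numbers $a_\chi(K)$, one for each character, and these are powers of $p$ when $K$ is large. The main difficulty is to identify the exponents. We do this for all primes at once, by deducing from Artin reciprocity that the numbers $a_\chi$ satisfy the same product formula as the $p$-parts of $|G|/\chi(1)$.

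Several ideas come from elsewhere. For $p$-groups, the homomorphisms from $\Gamma_K$ were counted by Yamagishi \cite{Ya}, and Ben-Bassat--Gropper \cite{BG} recast his formula as a field theory in the style of \cite{DW}. The cancellation of chains goes back to Kn\"orr--Robinson \cite{KR}. Covers of curves were recently used, by a different method, to prove Alperin's weight conjecture \cite{OAI}; we do not use that result. Lemma \ref{lem:constant} is modelled on geometric local class field theory \cite{Fa}, and the search for a product formula was prompted by Clausen's $J$-homomorphisms \cite{Cl}.

Section \ref{sec:red} deduces Theorems \ref{thm:MN} and \ref{thm:Dade} from Theorem \ref{thm:main}. Section \ref{sec:prelim} fixes notation. Section \ref{sec:covers} describes how branched covers of the curve deform and degenerate. Section \ref{sec:a} introduces the numbers $a_\chi$, and Section \ref{sec:rec} computes them.

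\section{Reduction to the Counting Formula}\label{sec:red}

In this section we assume Theorem \ref{thm:main}. Write $n=[K:\Q_p]$, and let $P_K\lhd\Gamma_K$ be the wild inertia group. Implied constants depend only on $G$.

\begin{lemma}\label{lem:fields}
Let $U$ be as in Theorem \ref{thm:MN}. There are fields $K$ of arbitrarily large degree such that $\Gamma_K$ has image $U$ in $\galh$ and $\varepsilon_K=1$ for all subquotients of $G$.
\end{lemma}

\begin{proof}
Suppose that $\Gamma_K$ has image $U$, and let $\ell$ be any prime. We claim that $K(\pi^{1/\ell})\not\subset K(\zeta_{|G|})$ for some uniformizer $\pi$. Otherwise $\mu_\ell\subset K$, and since the uniformizers generate $K^\times$, the group $U$ has a quotient isomorphic to $K^\times/K^{\times\ell}$. This quotient has rank $2$ if $\ell\neq p$ and rank at least $3$ if $\ell=p$, contrary to the hypothesis on $U$.

For such a $\pi$, the Galois group of $K(\pi^{1/\ell})$ again has image $U$. Start from the fixed field of $U$ and repeat this step. Each step replaces every $\varepsilon_K(\chi)$ by its $\ell$th power, and the lemma follows.
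\end{proof}

\begin{lemma}\label{lem:bound}
The number of $\rho\in\Hom(\Gamma_K,G)$ with $|\rho(P_K)|\leq p^j$ is $O(p^{nj})$.
\end{lemma}

\begin{proof}
Fix $Q=\rho(P_K)$. As $\Gamma_K/P_K$ has two generators, there are at most $|G|^2$ choices for the induced map to $\mathrm N_G(Q)/Q$. We lift it through the factors $M$ of the derived series of $Q$. At each step there are at most $|Z^1(\Gamma_K,M)|\leq|M|^{n+2}$ choices, by local duality and the Euler characteristic formula \cite[7.2.6, 7.3.1]{NSW}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:MN}]
Let $N=\mathrm N_G(P)$. A homomorphism with $\rho(P_K)=P$ has image in $N$, and $P$ has $[G:N]$ conjugates. Hence Lemma \ref{lem:bound} gives
\[\frac{|\Hom(\Gamma_K,G)|}{|G|}-\frac{|\Hom(\Gamma_K,N)|}{|N|}=O\bigl((|P|/p)^n\bigr).\]
Take $K$ as in Lemma \ref{lem:fields}, divide by $|P|^n$ and let $n\to\infty$. By Theorem \ref{thm:main}, the group $U$ has equally many fixed points on $\Irr_{p'}(G)$ and on $\Irr_{p'}(N)$. The hypothesis on $U$ passes to its subgroups, so the two $U$-sets are isomorphic.
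\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Dade}]
Let $Z_0\leq Z$ and use bars for quotients by $Z_0$. Writing $|c|$ for the length of a chain, we have
\begin{equation}\label{eq:chains}
\sum_{c\bmod G}(-1)^{|c|}\frac{|\Hom(\Gamma_K,\bar G_c)|}{|\bar G_c|}=\frac1{|\bar G|}\sum_{\rho\colon\Gamma_K\to\bar G}\ \sum_{c\text{ stable under }\rho}(-1)^{|c|}.
\end{equation}
Suppose that $\rho(P_K)\not\leq\bar Z$, and let $R$ be the preimage of $\bar Z\rho(P_K)$ in $G$. The poset of $\rho$-stable $p$-subgroups $Q>Z$ is contractible, by way of $Q\leq QR\geq R$. So the inner sum vanishes for this $\rho$, and \eqref{eq:chains} is $O(|\bar Z|^n)$ by Lemma \ref{lem:bound}.

For $K$ as in Lemma \ref{lem:fields}, the left side is $\sum_d m_d\,(p^d/|Z_0|)^n$, where $m_d$ is the total of the alternating sums in the theorem over all $\nu$ trivial on $Z_0$. Thus $m_d=0$ when $p^d>|Z|$. By M\"obius inversion in $Z_0$, the total over all $\nu$ with a given kernel vanishes. These $\nu$ are conjugate under $\Gal(\Q(\zeta_{|G|})/\Q)$, which commutes with $U$, so their alternating sums are equal.
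\end{proof}

\section{Notation and Preliminaries}\label{sec:prelim}

For $\chi\in\Irr(G)$ we put $\lambda_\chi=|G|/\chi(1)$. We write $\omega_\chi$ for the central character and $e_\chi$ for the central idempotent. The coefficient of $g$ in an element $z$ of the group algebra is $z(g)$, so $e_\chi(g)=\chi(g^{-1})/\lambda_\chi$. We identify the roots of unity in $\bar K$ with those in $\mathbb C$.

\subsection{The Curve}
Let $\pi$ be a uniformizer of $K$ and let $C_0$ be the tilt of $\mathbb C_p$. The letter $C$ always denotes a complete algebraically closed valued extension of $C_0$. For a perfectoid space $S$ over $C_0$, let $X_S=Y_S/\mathrm{Frob}^{\Z}$ be the adic Fargues--Fontaine curve of $K$. We use the following facts; see \cite{FF}, \cite[II.1, II.2, IV.7]{FS} and \cite{We}.

\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} The classical points $x$ of $Y_C$ are the zeros of the elements $\xi=\pi-[a]$ with $0<|a|<1$. The residue field $k(x)$ is algebraically closed of characteristic $0$, and each of its elements is the value of a Teichm\"uller element $[c]$. The ring of a connected affinoid open subset of $Y_C$ is a principal ideal domain whose maximal ideals are its classical points.
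\item\label{F2} Let $\Div$ be the diamond over $C_0$ that classifies divisors of degree one on the curve. Then $\Div_C$ is locally isomorphic to $Y_C^\diamond$. The finite \'etale covers of $X_C$, and also those of $\Div_C$, correspond to finite \'etale $K$-algebras.
\item\label{F3} The sections of $\cO(1)$ form a perfectoid open unit disc $\D$, on which $K$ acts through the Lubin--Tate group, and $\D^*/K^\times=\Div$, where $\D^*=\D\setminus\{0\}$. The diamond $\wt\D=\Spd\mathbb C_p\times_{\bar{\mathbb F}_p}\Spd C_0$ is a torsor over $\Div$ under the Weil group $W_K$. Its pushout along the reciprocity map $W_K\to K^\times$ is $\D^*$.
\end{enumerate}

A point of $\wt\D(C)$ is a classical point $x\in X_C$ together with a $K$-embedding $\bar K\to k(x)$. We call it an \emph{oriented point}. Let $\Conf_r\subset\wt\D^r$ be the space of $r$ oriented points with distinct images in $\Div$. The next lemma shows in particular that $\Conf_r$ is connected.

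\begin{lemma}\label{lem:conn}
Let $S$ be a diamond over $C_0$, and let $\Omega\subset\wt\D\times S$ be the complement of the preimages of finitely many elements of $\Div(S)$. The geometric fibres of $\Omega\to S$ are connected. A finite \'etale cover of $\Omega$ that is trivial on all of them is the pullback of a unique finite \'etale cover of $S$.
\end{lemma}

\begin{proof}
By descent \cite[Proposition 9.7]{Sch}, we may assume that $S$ is affinoid perfectoid and that the given points lift to $t_i\in\D^*(S)$. The complement of the orbits $K^\times t_i$ in $\D^*\times S$ is an increasing union of subsets $\Omega_j$, each obtained from a closed annulus by deleting finitely many small open discs. Their geometric fibres are connected and contain Gauss points centred at $0$.

Now $\wt\D$ is the inverse limit of the punctured discs attached to the finite extensions $\bar{\mathbb F}_p((T'^{1/p^\infty}))$ of $\bar{\mathbb F}_p((T^{1/p^\infty}))$. A Gauss point centred at $0$ has a single preimage in each of these. So the preimage $\wt\Omega_j$ of $\Omega_j$ is quasi-compact with connected geometric fibres. A cover of $\wt\Omega_j$ that is trivial on a geometric fibre is trivial over an \'etale neighbourhood of the corresponding point of $S$ \cite[Proposition 11.23]{Sch}. By connectedness, its sections form a finite \'etale cover of $S$ that does not depend on $j$.
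\end{proof}

\subsection{Annuli}
We normalize absolute values on $Y_C$ by $|[c]|=|c|$. An \emph{annulus} is a subset $U=\{s_1\leq|\tau|\leq s_2\}$ of $Y_C$ with $s_1<s_2$ in $|C|$, where either $\tau=\pi$ and $0<s_1<s_2<1$, or $\tau=\pi-[a]$ and $s_2<|a|$. In the second case we allow $s_1=0$, which gives a disc. Each positive radius $s$ in the range has a Gauss point, at which
\[\Bigl|\sum_j[c_j]\tau^j\Bigr|=\max_j|c_j|s^j.\]
(For $\tau=\pi-[a]$, evaluate at the zero of $\tau-[c]$, with $c$ generic of absolute value $s$ in a larger field.) Finite sums of this form are dense in $\cO(U)$, as one sees by repeatedly subtracting a Teichm\"uller element and dividing by $\tau$. The Gauss points of radii $s_1$ and $s_2$ are the \emph{ends} of $U$; a disc has one end. The norm of $\cO(U)$ is the maximum of the norms at the ends.

\subsection{Covers}
Let $D$ be a sum of disjoint divisors of degree one on $X_S$. We only consider covers of bounded degree, and we fix an integer $E$ divisible by all possible ramification indices. A \emph{cover of $X_S$ branched along $D$} is a finite \'etale cover of the $E$th root stack along $D$. Over an affinoid with ring $B$ on which $D$ has equation $f$, this means a $\Z/E$-graded finite \'etale algebra over $B[y]/(y^E-f)$. For $S=\Spa C$, Abhyankar's lemma identifies these with the finite normal covers that are \'etale outside $D$. We use the same definition on annuli and on ordinary curves. A cover of a small annulus around the zero of $\xi$ is \emph{Kummer} if it is split by adjoining $\xi^{1/E}$. Kummer covers correspond to finite $\mu_E$-sets.

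\subsection{The Transfer}\label{sec:transfer}
Let $\Lambda$ be a cyclic group, written additively, whose order $m>1$ is a power of an odd prime $\ell$. Let $\Lambda_1$ be its subgroup of order $\ell$. A \emph{weighted $\Lambda$-set} is a finite $\Lambda$-set $V$ with an invariant function $w\colon V\to\Z_\ell$. We write $|V|$ for its total weight.

Each free orbit $O\subset V$ is a $\Lambda$-torsor, and we let $\delta(V)$ be the sum of the torsors $w(O)\cdot O$. An automorphism $\sigma$ of $V$ acts on $\delta(V)$ by an element $\delta(\sigma\mid V)\in\Lambda$, and this defines a homomorphism $\Aut(V)\to\Lambda$. If $v_i$ represent the free orbits and $\sigma v_i=\beta_iv_{\sigma(i)}$, then $\delta(\sigma\mid V)=\sum_i w(v_i)\beta_i$.

\begin{lemma}\label{lem:transfer}
\begin{enumerate}[label=(\alph*)]
\item For $\beta\in\Lambda$ we have $\delta(\beta\mid V)=\theta(V)\beta$, where $\theta(V)=(|V|-|V^{\Lambda_1}|)/m$.
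\item If $\sigma$ acts trivially on $V'$, then $\delta(\sigma\mid V'\times V)=|V'|\,\delta(\sigma\mid V)$.
\item Inducing $V$ from a subgroup of $\Lambda$ does not change $\delta(\sigma\mid V)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (a) and (c) follow from the formula. For (b), the free orbits of $V'\times V$ are represented by the pairs $(v',v_i)$ with $v'$ arbitrary, and the pairs $(v'_j,v)$ with $v\in V^{\Lambda_1}$. The second set of representatives is $\sigma$-stable and contributes nothing.
\end{proof}

\section{Deformation and Degeneration of Covers}\label{sec:covers}

\subsection{Bounded Bases}

\begin{lemma}\label{lem:basis}
Let $M$ be a finite free module over the ring $B$ of an annulus, with a norm $\|\cdot\|_i$ on its fibre at each end. Then $M$ has a basis $e_j$ such that $\|\sum f_je_j\|_i\geq\frac12\max|f_j|_i\|e_j\|_i$ at each end.
\end{lemma}

\begin{proof}
Each fibre has bases that are arbitrarily close to orthogonal. By weak approximation, after changing the norms by a factor close to $1$, some basis of $M\otimes\operatorname{Frac}B$ is orthogonal at both ends. We may scale it so that its span contains $M$. By \ref{F1} it then suffices to prove the following: if $M$ has a basis orthogonal at both ends, then so does the kernel of a surjection $\psi\colon M\to k(x)$.

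Scale by Teichm\"uller elements so that each $\psi(e_j)$ is $0$ or $1$. We set aside the $e_j$ with $\psi(e_j)=0$. Choose $c$ with $\tau(x)=[c](x)$, so that $\tau-[c]$ generates the ideal of $x$. For a disc, let $e_1$ have minimal norm, and take $(\tau-[c])e_1$ and the $e_j-e_1$.

Otherwise put $g=\tau/[c]$, so that $|g|_1\leq1\leq|g|_2$. Suppose that $j\neq j'$ and that some $g^ke_{j'}$ has norm at most that of $e_j$ at both ends. Then we replace $e_j$ by $e_j-g^ke_{j'}$, which preserves orthogonality, and set it aside. When this is no longer possible, let $e_1,\dots,e_h$ be the remaining vectors. Multiply them by powers of $g$ and reorder them so that, with $e_{h+1}=ge_1$, the ratio $\|e_j\|_2/\|e_j\|_1$ is nondecreasing for $1\leq j\leq h+1$. As no further replacement is possible, $\|e_j\|_1$ is nonincreasing and $\|e_j\|_2$ is nondecreasing.

The vectors $e_j-e_{j+1}$ have determinant $1-g$, so they complete a basis of the kernel. At the $i$th end, the product of their norms is at most $|1-g|_i\prod_{j\leq h}\|e_j\|_i$. This is the norm of their exterior product, so they are orthogonal.
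\end{proof}

\subsection{Limits}
Fix an ultrafilter on a set of indices $n$. Limits and the phrase ``for most $n$'' refer to it. For Banach rings $B_n$, let $B^\natural$ be the ring of bounded families, modulo those that vanish for most $n$. Let $J$ be the ideal of families tending to $0$. The pair $(B^\natural,J)$ is henselian, by Newton's method. For fields $C_n$, the quotient $C^*=C^\natural/J$ is again complete and algebraically closed. We use two kinds of annuli $U_n=\{s_1\leq|u_n|\leq s_2\}$ in $Y_{C_n}$, with $s_1$ and $s_2$ fixed.

\begin{enumerate}[label=(\Roman*)]
\item\label{I} We take $u_n=\pi$, and $U^*$ is the corresponding annulus in $Y_{C^*}$.
\item\label{II} We take $u_n=\xi_n/[\epsilon_n]$, where $\epsilon_n\to0$ and $\xi_n=\pi-[a_n]$, with $|a_n|$ in a compact subset of $(0,1)$. The zeros $x_n$ of $\xi_n$ have a limit $x^*\in Y_{C^*}$. Here $U^*$ is the ordinary rigid analytic annulus $\{s_1\leq|u|\leq s_2\}$ over $k(x^*)$.
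\end{enumerate}

Put $B_n=\cO(U_n)$. In both cases $\sum[c_j]u^j\mapsto(\sum[c_{j,n}]u_n^j)_n$ extends to an isometric ring homomorphism $\cO(U^*)\to B^\natural/J$. In case \ref{II} we read $[c]$ as its value at $x^*$; the map is well defined and additive, because an element of $W_{\cO_K}(\cO_{C_n})$ vanishing at $x_n$ has norm at most $s_2|\epsilon_n|$ on $U_n$.

Write $U\Subset U'$ if $U'$ extends beyond each end of $U$. The terms of a family of sums that is bounded on $U'_n$ decay geometrically on $U_n$, uniformly in $n$. Therefore:
\begin{equation}\label{eq:montel}
\text{a bounded family of functions on $U'_n$ lies in $\cO(U^*)$ modulo $J$.}
\end{equation}

We say that divisors $D_n$ \emph{converge} to $D^*$ if they have equations $f_n$ that represent an equation $f^*$ of $D^*$. We always require $D^*$ to be reduced. A cover of $U^*$ branched along $D^*$ gives a graded finite \'etale algebra over $(B^\natural/J)[y]/(y^E-f^*)$. This lifts uniquely along $J$, and so gives a cover of $U_n$ branched along $D_n$ for most $n$. We call this family the \emph{specialization} of the cover.

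\begin{lemma}\label{lem:limit}
Let $U\Subset U'$, and suppose that $D_n$ converges to $D^*$ on $U'$. Every family of covers of $U_n'$ of bounded degree, branched along $D_n$, is over $U_n$ the specialization of a cover of $U^*$. Every family of morphisms between specializations over $U'_n$ is over $U_n$ the specialization of a unique morphism.
\end{lemma}

\begin{proof}
Let $A_n$ be the graded algebra of the cover, over $R_n=B'_n[y]/(y^E-f_n)$. The pairing
\[\langle a,b\rangle=\Tr_{A_n/B_n'}\bigl(ab/Ey^{E-1}\bigr)\]
is the coefficient of $y^{E-1}$ in $\Tr_{A_n/R_n}(ab)$, so it is perfect. Apply Lemma \ref{lem:basis} to each graded piece, with the spectral norms at the ends. After multiplying by monomials $[c]u_n^k$, the norms of the basis vectors lie between fixed positive bounds. Hence the structure constants are bounded.

Let $H$ be the field at an end and let $0\neq a\in A_n\otimes H$. Choose a field factor $L$ on which $a$ attains its norm, and let $b=Ey^{E-1}/a$ on $L$ and $b=0$ on the other factors. Then $\|b\|=O(1/\|a\|)$, while $\langle a,b\rangle=[L:H]$ has absolute value bounded below. Taking for $a$ a vector of the dual basis, we see that the dual basis is bounded.

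By \eqref{eq:montel}, the structure constants define a graded algebra $A^*$ over $R^*=\cO(U^*)[y]/(y^E-f^*)$. It is free over $\cO(U^*)$ and its pairing is perfect. Since $D^*$ is reduced, $R^*$ is a product of Dedekind domains. So $A^*$ is projective over $R^*$, and hence \'etale. The specialization of $A^*$ agrees with $(A_n)$ modulo $J$, and this identification lifts to an isomorphism because the pair is henselian.

A morphism does not increase spectral norms, and coordinates are given by pairing with the dual basis. So the matrices of a family of morphisms are bounded. The last assertion now follows from \eqref{eq:montel} and the uniqueness of lifts.
\end{proof}

A cover of $X_C$ is a cover of a sufficiently long annulus of type \ref{I}, together with a gluing isomorphism for Frobenius. So Lemma \ref{lem:limit} gives the following.

\begin{corollary}\label{cor:limit}
Suppose that $D_n\subset X_{C_n}$ converges to $D^*\subset X_{C^*}$. Then specialization is an equivalence from covers of $X_{C^*}$ branched along $D^*$ to families of covers of $X_{C_n}$ of bounded degree branched along $D_n$, defined for most $n$.
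\end{corollary}

\subsection{Moving the Branch Points}

\begin{proposition}\label{prop:constant}
Let $S$ be a diamond over $C_0$ with disjoint points $x_1,\dots,x_r\in\Div(S)$. At each geometric point of $S$, there are finitely many isomorphism classes of covers of degree at most $d$ branched at the $x_i$. The category of these covers, together with their local monodromy, is unchanged by extension of $C$ and is \'etale locally constant on $S$.
\end{proposition}

\begin{proof}
By descent we may assume that $S$ is affinoid perfectoid. By \cite[Proposition 2.6.8]{KL}, applied on a fundamental annulus, covers and morphisms over a cofiltered limit of affinoid perfectoid spaces spread out to a finite stage. The locus where two morphisms between families agree is given by an idempotent, so it is open and closed.

Let $C\subset C'$. Then $\Spa C'$ is a cofiltered limit of perfections $S'$ of connected affinoid rigid spaces over $C$, and each $S'$ has a $C$-point $s_0$. A morphism over $C'$ between covers defined over $C$ spreads out to some $S'$, where it must agree with its fibre at $s_0$. So base change to $C'$ is fully faithful.

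Next, the locus where two families are isomorphic is open, by spreading out. It is also closed: if $s$ is a limit of points $s_n$ of this locus, with fields $C_n$, then $C^*$ is a field over $s$, and Corollary \ref{cor:limit} applies. Hence a cover over $C'$, once spread out to some $S'$, is isomorphic to its fibre at $s_0$. So base change is an equivalence.

Given any sequence of covers over $C$, its limit over $C^*$ is thus defined over $C$. By Corollary \ref{cor:limit}, most terms of the sequence are isomorphic to that one cover. This proves finiteness.

Finally, spread out all covers and morphisms at a geometric point $s$ to an \'etale neighbourhood. Suppose that every smaller neighbourhood has a point at which they do not give the whole category. Take an ultrafilter on these neighbourhoods that converges to $s$. The resulting $C^*$ is a field over $s$, and we contradict Corollary \ref{cor:limit}. The local monodromy is the action of $\mu_E$ on the fibre over $y=0$, so it is locally constant too.
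\end{proof}

\subsection{Colliding Branch Points}

\begin{lemma}\label{lem:neck}
Fix $d$, and let $\xi=\pi-[a]$ with $|a|$ in a fixed compact subset of $(0,1)$. There are $L>p$ and $s_0>0$ such that, for $s\leq s_0$, every \'etale cover of degree at most $d$ of $\{s/L\leq|\xi|\leq sL\}$ is Kummer on $\{s/p\leq|\xi|\leq sp\}$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples with $L_n\to\infty$ and $s_nL_n\to0$. Take $|\epsilon_n|=s_n$. By Lemma \ref{lem:limit}, there is a finite \'etale cover of $\mathbb G_m^{\mathrm{an}}$ over $k(x^*)$ that specializes to them on every fixed annulus. This cover is algebraic by the $p$-adic Riemann existence theorem \cite{Lu}. So it is Kummer, a contradiction.
\end{proof}

\begin{proposition}\label{prop:fusion}
Let $x_n$ and $u_n$ be as in \ref{II}, and let $D_n=D'_n\sqcup D''_n$. Suppose that $D_n'\cup\{x_n\}$ converges to $D'\cup\{x^*\}$ on $X_{C^*}$, and that $D''_n$ converges in the coordinate $u_n$ to distinct points $b_1,\dots,b_j$ of the affine line. Then families of covers of $X_{C_n}$ of bounded degree branched along $D_n$ are equivalent to triples consisting of
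\begin{enumerate}[label=(\roman*)]
\item an \emph{outer cover} of $X_{C^*}$, branched along $D'\cup\{x^*\}$;
\item an \emph{inner cover} of $\mathbb P^1_{k(x^*)}$, branched at $b_1,\dots,b_j,\infty$;
\item an isomorphism between the Kummer covers that they define near $x^*$ and near $\infty$.
\end{enumerate}
The equivalence commutes with automorphisms of the fields $C_n$ that preserve $x_n$ and $D_n$.
\end{proposition}

\begin{proof}
A cover that is Kummer on each of a chain of overlapping annuli is Kummer on their union. So by Lemma \ref{lem:neck} there are $R$ and $s$ such that, for most $n$, all our covers are Kummer on the \emph{neck} $\{R|\epsilon_n|\leq|\xi_n|\leq s\}$. A cover of $X_{C_n}$ is glued from its restrictions to the two sides of the neck.

The restriction to the outer side extends uniquely over the disc as a Kummer cover branched at $x_n$. By Corollary \ref{cor:limit}, these restrictions correspond to covers as in (i). By Lemma \ref{lem:limit}, the restrictions to the inner side correspond to covers of the analytic affine line that are Kummer outside a disc. These extend over $\infty$ and are algebraic by GAGA, which gives (ii). The gluing datum on the neck is (iii). Every step is functorial.
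\end{proof}

\section{The Numbers $a_\chi$}\label{sec:a}

\subsection{Counting Torsors}
Let $\bG$ be a finite group scheme over $K$ and let $G=\bG(\bar K)$. A $\bG$-torsor $\mathcal T$ on $X_C$ that is branched at oriented points $x_1,\dots,x_r$ has a local monodromy $g_i\in G$ at $x_i$, defined up to conjugacy. For central elements $z_i\in\mathbb CG$ put
\[N(z_1,\dots,z_r)=\sum_{\mathcal T}\frac{z_1(g_1)\cdots z_r(g_r)}{|\Aut\mathcal T|},\qquad a_\chi(K,\bG)=N(e_\chi).\]
These sums are finite and do not depend on $C$ or on the oriented points, by Proposition \ref{prop:constant} and the connectedness of $\Conf_r$.

The group $\Gamma_K$ acts on the conjugacy classes of homomorphisms $\hat\Z(1)\to G$, hence on the classes of $G$ and on the $e_\chi$. We call $\chi$ \emph{rational} if $e_\chi$ is fixed. For a constant group this means that $\chi\in\Irr_K(G)$.

\begin{proposition}\label{prop:tqft}
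We have $N(z_1,\dots,z_r)=\sum_\chi a_\chi(K,\bG)\,\omega_\chi(z_1\cdots z_r)$, and $a_\chi(K,\bG)=0$ unless $\chi$ is rational. In particular,
\begin{equation}\label{eq:sum}
\sum_{\chi\text{ rational}}a_\chi(K,\bG)=\frac{|Z^1(\Gamma_K,G)|}{|G|}.
\end{equation}
\end{proposition}

\begin{proof}
Let all $r$ points approach one oriented point, as in Proposition \ref{prop:fusion}. By the Riemann existence theorem, an inner torsor with a base point on the neck is a tuple $(g_1,\dots,g_r)$, and it can be glued to the outer torsors with monodromy $g_1\cdots g_r$. Hence $N(z_1,\dots,z_r)=N(z_1\cdots z_r)$, which is the first assertion.

Changing the orientation of one point by $\sigma\in\Gamma_K$ gives $N(\sigma z,e_\chi)=N(z,e_\chi)$ for all $z$. So $a_\chi=0$ or $\chi$ is rational. Finally, \eqref{eq:sum} is the formula for $N(1)$, by \ref{F2}.
\end{proof}

\subsection{A Family of Abelian Covers}\label{sec:family}
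Let $K'/K$ be cyclic with generator $\gamma$, and let $r\geq3$. On the torus $T=\Res_{K'/K}\mathbb G_m$ consider the isogeny
\[\phi(\alpha)=\alpha^{r-1}\gamma(\alpha).\]
Its kernel is geometrically cyclic of order $|(1-r)^{[K':K]}-1|$, because the cokernel of $\phi$ on cocharacters is generated by any one of the standard cocharacters. Let $Q$ be a quotient of $\ker\phi$. For $\alpha\in K'^\times$, the fibre $\phi^{-1}(\alpha)$ gives a $Q$-torsor $Q_\alpha$ over $K$. If $Q$ is a direct factor of $\ker\phi$, every $Q$-torsor arises in this way, since $H^1(K,T)=0$.

The curve $X'=X\otimes_KK'$ is the Fargues--Fontaine curve of $K'$. From now on $\D$ refers to sections of $\cO(1)$ on $X'$; the space $\wt\D$ is the same for $K$ and $K'$. Fix an isomorphism $\gamma^*\cO(1)\cong\cO(1)$ over $C_0$, so that $\gamma$ acts semilinearly on $\D$. A point of $\Conf_r$ gives sections $t_1,\dots,t_r\in\D^*$ whose zeros have distinct images $x_i$ in $X$. Put $h=t_1\cdots t_r$. The local sections $w$ of $\cO(1)$ with
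\[w^{r-1}\gamma(w)=h\]
form a torsor under $\ker\phi$ on the complement of the $x_i$ in $X$. Let $X_h\to X$ be the resulting $Q$-cover. Near $x_i$, the section $h$ is a unit times a standard cocharacter evaluated at a local parameter. So $X_h$ is totally ramified at each $x_i$, and it forms a family of covers over $\Conf_r$.

We will use the following degeneration. Let $t,t'\in\D^*(C)$ have different zeros, let $b_1,\dots,b_r\in K$ be distinct, and let $\alpha\in K'^\times$. For $\epsilon\in K^{\times E}$ tending to $0$, take
\begin{equation}\label{eq:cluster}
t_1=\alpha(t-\epsilon b_1t'),\qquad t_i=t-\epsilon b_it'\ \ (1<i<r),\qquad t_r=\gamma(t-\epsilon b_rt').
\end{equation}
The $x_i$ approach the image $x$ of the zero $x'$ of $t$. Near $x$ we identify $X$ with the sheet of $X'$ through $x'$, and use the coordinate $u=t/\epsilon t'$. Let $\iota\colon\mathbb G_m\to T_{K'}$ be the cocharacter of this sheet. Let $\cC\to\mathbb P^1_{K'}$ be the $Q$-cover obtained by pulling back $\phi$ along
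\begin{equation}\label{eq:inner}
u\longmapsto\prod_{i<r}\iota(1-b_i/u)\cdot\gamma\iota(1-b_r/u).
\end{equation}
It is unramified and trivialized over $u=\infty$.

\begin{lemma}\label{lem:cluster}
In the degeneration \eqref{eq:cluster}, the outer cover of $X_h$ is the constant torsor $Q_\alpha$. The inner cover is $\cC$, twisted by $Q_\alpha$.
\end{lemma}

\begin{proof}
We have $h=\alpha\,\phi(t)\prod_{i<r}(1-b_i/u)\cdot\gamma(1-b_r/u)$. The function $1/u$ tends to $0$ uniformly outside any disc around $x'$ in $X'$. Moreover $\phi$ has a unique analytic inverse near $1\in T$, given by the logarithm and exponential. So away from $x$ the factors after $\alpha\phi(t)$ have a canonical preimage under $\phi$. Near $x$ the same holds for their quotient by \eqref{eq:inner}.
\end{proof}

\subsection{Change of Field}

\begin{lemma}\label{lem:twist}
Let $Q$ act on a finite $K$-group $\bN$, and let $\bN_\alpha$ be the twist of $\bN$ by $Q_\alpha$. Suppose that an irreducible character $\psi$ of $\bN$ extends to a rational character $\hat\psi$ of $\bN\rtimes Q$. Count the lifts of $X_h$ to an $(\bN\rtimes Q)$-torsor branched at the $x_i$, with weights $\prod_ie_{\hat\psi}(g_i)/|\Aut|$. For every $\alpha$, the result is $|Q|^{-r}a_\psi(K,\bN_\alpha)$. In particular $a_\psi(K,\bN_\alpha)=a_\psi(K,\bN)$.
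\end{lemma}

\begin{proof}
The count is constant on $\Conf_r$, and it does not involve the orientations since $\hat\psi$ is rational. We evaluate it in the degeneration \eqref{eq:cluster}. Let $e^{(s)}$ be the part of $e_{\hat\psi}$ supported over $s\in Q$. Then $e^{(s)}e^{(s')}=e^{(ss')}/|Q|$ and $e^{(1)}=e_\psi/|Q|$. The monodromies $s_i$ of $\cC$ have product $1$, so the inner lifts contribute $\prod_i e^{(s_i)}=|Q|^{-r}e_\psi$. The outer lifts are the $\bN_\alpha$-torsors branched at $x$.
\end{proof}

Now let $\chi$ be a rational character of $\bG$, and let $d=|Q|$. Apply the lemma to $\bN=\Res_{Q/K}\bG$ and $\psi=\chi^{\otimes d}$, with $\hat\psi$ the tensor induced character. The lifts are the $\bG$-torsors on $X_h$. If $g$ is the monodromy at the point of $X_h$ above $x_i$, the weight at $x_i$ is $\lambda_\chi^{1-d}e_\chi(g)/d$. Therefore
\begin{equation}\label{eq:Xh}
\sum_{\bG\text{-torsors }\mathcal T\text{ on }X_h}\frac{e_\chi(g_1)\cdots e_\chi(g_r)}{|\Aut\mathcal T|}=a_\chi(K,\bG)^d\,\lambda_\chi^{r(d-1)}.
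\end{equation}

\begin{corollary}\label{cor:mult}
If $\chi$ is rational, and $L/K$ is Galois or is generated by a root of a uniformizer, then $a_\chi(L,\bG)=a_\chi(K,\bG)^{[L:K]}$.
\end{corollary}

\begin{proof}
With $\bN$ as above, $\bN_\alpha=\Res_{Q_\alpha/K}\bG$. So by Lemma \ref{lem:twist}, the product of the $a_\chi(L_i,\bG)$ over the residue fields $L_i$ of $Q_\alpha$ does not depend on $\alpha$.

Let $d$ be a prime and $K'=K(\mu_d)$. Choose $r$ so that $\gamma$ acts on $\mu_d$ by the power $1-r$ and $d^2\nmid(1-r)^{[K':K]}-1$. The $d$-primary part of $\ker\phi$ is then the constant group $\mu_d(K')\subset T(K)$. Taking this for $Q$ proves the assertion for cyclic extensions of degree $d$. It follows for all Galois extensions, since they are solvable.

For $L=K(\pi^{1/d})$ with $d\geq 2$ arbitrary, take $K'=K$, $r=d(d+1)$ and $Q=\mu_d$. Compare the torsor of $d$th roots of $\pi$ with the trivial torsor, whose residue fields are Galois over $K$.
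\end{proof}

\begin{proposition}\label{prop:power}
Let $G$ be a finite group and suppose that $\mu_{4|G|}\subset K$. Then each $a_\chi(K,G)$ is a power of $p^{[K:\Q_p]}$. It equals $1$ if $p\nmid|G|$.
\end{proposition}

\begin{proof}
Let $n=[K:\Q_p]$, and let $K_j/K$ be unramified of degree $j$. By \eqref{eq:sum} and Corollary \ref{cor:mult},
\begin{equation}\label{eq:powersum}
\sum_{\chi\in\Irr(G)}a_\chi(K,G)^j=\frac{|\Hom(\Gamma_{K_j},G)|}{|G|}\qquad(j\geq1).
\end{equation}
First let $P\leq G$ be a nontrivial $p$-group. The maximal pro-$p$ quotient of $\Gamma_K$ has the single relation $x_1^{w}[x_1,x_2]\cdots[x_{n+1},x_{n+2}]$, where $w=|\mu_{p^\infty}(K)|$ is divisible by $|P|$ \cite[3.9.11, 7.5.11]{NSW}. The same holds for $K_j$. By Frobenius's formula for surface groups, the right side of \eqref{eq:powersum} for $P$ is $\sum_\psi\lambda_\psi^{nj}$. So each $a_\psi(K,P)$ is a power of $p^n$.

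Next let $H=P\rtimes A\leq G$, with $A$ an abelian $p'$-group. Let $A_\psi$ be the stabilizer of $\psi\in\Irr(P)$, so that $\psi$ extends to $PA_\psi$. The lifts to $H$ of a homomorphism $\rho\colon\Gamma_K\to A$ are the cocycles with values in the twist $P_\rho$. The character $\psi$ is rational for $P_\rho$ exactly when $\rho$ has image in $A_\psi$, and there are $|A_\psi|^2$ such $\rho$. For them, Lemma \ref{lem:twist} applied to each cyclic factor of $A_\psi$ in turn gives $a_\psi(K,P_\rho)=a_\psi(K,P)$. Doing the same over $K_j$, we get
\[\frac{|\Hom(\Gamma_{K_j},H)|}{|H|}=\sum_{\psi\in\Irr(P)/A}|A_\psi|\,a_\psi(K,P)^j.\]
At $j=0$ the right side is $|\Irr(H)|=|\Hom(\Z^2,H)|/|H|$.

The subgroups $H$ of this form are closed under passing to subgroups, and they include every image of $\Gamma_{K_j}$ and of $\Z^2$ in $G$. By M\"obius inversion there are integers $n_H$ such that $|\Hom(\Gamma,G)|=\sum_Hn_H|\Hom(\Gamma,H)|$ for all these groups $\Gamma$. Hence $\sum_\chi a_\chi(K,G)^j=\sum_bc_bb^j$ for $j\geq1$, where $b$ runs over powers of $p^n$ and $\sum_bc_b=|\Irr(G)|$. Only $b=1$ occurs if $p\nmid|G|$. It follows that $b$ occurs exactly $c_b$ times among the $a_\chi(K,G)$, and this accounts for all $\chi$.
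\end{proof}

\section{Reciprocity and the Proof of Theorem \ref{thm:main}}\label{sec:rec}

Fix a finite group $G$ and $\chi\in\Irr(G)$, and put $\lambda=\lambda_\chi$ and $e=4|G|$. We compare $(G,\chi)$ with $(A,1)$, where $A$ is cyclic of order $\lambda$. The two pairs have the same value of $\lambda$. If $\mu_e\subset K$, then $|\Hom(\Gamma_K,A)|=\lambda^2\lambda_p^{[K:\Q_p]}$ by Kummer theory, where $\lambda_p$ is the $p$-part of $\lambda$. So \eqref{eq:powersum} gives
\begin{equation}\label{eq:A}
a_1(K,A)=\lambda_p^{[K:\Q_p]}.
\end{equation}

\subsection{The Setting}
Choose a prime $\ell\equiv1\pmod e$ and an embedding $\Q(\zeta_e)\subset\Q_\ell$. Let $r>1$ be a power of $\ell$, let $F=\Q(\zeta_{er})$, and let $\Sigma$ be the set of places of $F$ dividing $e\ell$. We take $r$ so large that $\mu_{r\ell}\not\subset F_v$ for all $v\in\Sigma$.

Let $m\geq r$ be a further power of $\ell$, and put $F'=F(\zeta)$ with $\zeta=\zeta_m$. Each $v\in\Sigma$ has a single extension to $F'$. The group $\Gal(F'/F)$ is generated by $\gamma\colon\zeta\mapsto\zeta^{1-r}$. The $\ell$-part of $(1-r)^{m/r}-1$ is $m$, and $\phi(\zeta)=1$. So the $\ell$-primary part of $\ker\phi$ is the constant group $\Lambda=\langle\zeta\rangle$.

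Fix $v\in\Sigma$, and use Section \ref{sec:family} with $K=F_v$, $K'=F'_v$ and $Q=\Lambda$. The residue characteristic of $K$ may now be any prime dividing $e\ell$. By Proposition \ref{prop:power},
\begin{equation}\label{eq:cong}
a_\psi(K,H)\equiv1\pmod\ell\qquad\text{whenever $|H|$ divides $|G|$ and $\psi\in\Irr(H)$.}
\end{equation}
Indeed, for $v\nmid\ell$ this number is a power of the size of the residue field, and for $v\mid\ell$ it is $1$. Put $a_v=a_\chi(K,G)$ and $a'_v=a_1(K,A)$.

Let $V_G(h)$ be the $\Lambda$-set of isomorphism classes of $G$-torsors on $X_h$ branched only above the $x_i$, with the weights in \eqref{eq:Xh}. These weights lie in $\Z_\ell$. Define $V_A(h)$ in the same way. Let $V(h)$ be the disjoint union of the two sets, with the weights on $V_A(h)$ negated.

Near a ramified point of $X_h$, the action of $\Lambda$ lifts uniquely to the local Kummer cover of degree $e$. A \emph{framing} of a $G$-torsor is a trivialization over this cover. Framed torsors have no automorphisms. If an element of $\Lambda$ fixes the class of a torsor, it fixes each of its framed classes, because it acts on their $G$-orbit by an automorphism and $\ell\nmid|G|$. Hence the $\Lambda_1$-fixed torsors, framed or not, are exactly the pullbacks of the torsors on $X_h/\Lambda_1$, with the same automorphisms. The weights agree too, because $g^\ell=g$ in $G$. So \eqref{eq:Xh} gives
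\begin{equation}\label{eq:theta}
\theta(V(h))=\lambda^{-r}\bigl(\Theta_m(a_v\lambda^r)-\Theta_m(a'_v\lambda^r)\bigr),\qquad\text{where }\Theta_m(x)=\frac{x^m-x^{m/\ell}}{m}.
\end{equation}

\subsection{The Transfer in Families}
By Proposition \ref{prop:constant}, the sets $V(h)$ form a finite \'etale cover of $\Conf_r$. So the $\delta(V(h))$ form a $\Lambda$-torsor $\delta$ on $\Conf_r$. The comparison with $A$ is made so that $\delta$ does not ramify where two branch points meet.

\begin{lemma}\label{lem:residue}
The torsor $\delta$ is trivial on every geometric fibre of each projection $\Conf_r\to\Conf_{r-1}$.
\end{lemma}

\begin{proof}
Fix $t_2,\dots,t_r$ over $C$ and let $t_1$ vary. Choose a torsion-free open subgroup $B\subset K'^\times$ of finite index. Multiplication by $\alpha\in B$ identifies $X_h$ with $X_{\phi(\alpha)h}$. So $\delta$ descends to the complement of finitely many classical points in $\D^*_C/\phi(B)$. By \ref{F3}, this quotient is the space $\Div_C$ of a finite extension of $K'$. If $\delta$ extends over the punctures, then it becomes trivial on $\wt\D_C$ by \ref{F2}, and we are done.

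By Lemma \ref{lem:neck}, $\delta$ is Kummer on a small punctured disc around a puncture. Suppose that it is nontrivial there. Then it is nontrivial over each of the Gauss points that approach the puncture. So there are geometric points $\Spa C_n$ above these Gauss points, and $\sigma_n\in\Aut(C_n/C)$ fixing them, such that $\sigma_n$ acts nontrivially on $\delta$. Lift these points to sections $t_{1,n}$ converging to a lift $t_{1,0}\in\D^*(C)$ of the puncture. Then $\sigma_nt_{1,n}=\phi(\alpha_n)t_{1,n}$, where $\alpha_n\in B$ tends to $1$.

The moving branch point approaches one of the fixed ones. Apply Proposition \ref{prop:fusion}, with the fixed point at $u=0$ and the moving point at $u=1$. Let $X_{\rm out}$ and $X_{\rm in}$ be the outer and inner covers of $X_h$. The monodromies at the two points are generators of $\Lambda$ that differ by a power of $1-r$. As $\ell$ is odd, their sum is again a generator. So $X_h$ is connected over the neck, and $X_{\rm in}$ is totally ramified at $0,1,\infty$. Thus $X_{\rm in}$ has genus $(m-1)/2$, and $X_{\rm in}/\Lambda_1$ has genus $(m/\ell-1)/2$.

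Let $R_{\rm out}(g)$ and $R_{\rm in}(g)$ be the weighted $\Lambda$-sets of $G$-torsors on $X_{\rm out}$ and $X_{\rm in}$ that are framed on the neck and have monodromy $g$ there. Then
\[V_G(h)=\Bigl(\coprod_{g\in G}R_{\rm out}(g)\times R_{\rm in}(g)\Bigr)\Big/G.\]
We determine the action of $\sigma=(\sigma_n)$. The outer cover is given by the section $t_{1,0}t_2\cdots t_r$, which is defined over $C$. Since $\alpha_n\to1$, the action of $\sigma$ on it is the one coming from this model. The inner cover is defined over $\bar\Q$, which $\sigma$ fixes. So $\sigma$ acts on it as it does through that model, followed by a deck transformation $\beta\in\Lambda$. All framed torsors on the two sides are defined over $C$ and $\bar\Q$, respectively. Hence $\sigma$ acts on $V_G(h)$ as $\beta$ acting on the sets $R_{\rm in}(g)$ alone, followed by a change of the gluing by a fixed power of $g$. The latter permutation has order dividing $e$, so its transfer is zero.

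As above, an element of $\Lambda\times\Lambda$ that fixes a point of $V_G(h)$ fixes all framed pairs over it. So we may compute the transfer on framed pairs and divide by $|G|$. Lemma \ref{lem:transfer} gives
\[\delta(\sigma\mid V_G(h))=\frac1{|G|}\sum_g|R_{\rm out}(g)|\,\theta(R_{\rm in}(g))\,\beta.\]
By Frobenius's formula, $\sum_g|R_{\rm in}(g)|\,g=\lambda^{m-1}e_\chi$ and $\sum_g|R_{\rm in}(g)^{\Lambda_1}|\,g=\lambda^{m/\ell-1}e_\chi$. Using \eqref{eq:Xh}, we obtain
\[\delta(\sigma\mid V_G(h))=a_v^m\,\lambda^{r(m-1)}\,\frac{1-\lambda^{m/\ell-m}}{m}\,\beta.\]
The fraction lies in $\Z_\ell$, and $a_v^m\equiv1\pmod m$ by \eqref{eq:cong}. So this element depends only on $\lambda$ and $\beta$, and it is the same for $A$. Thus $\sigma_n$ acts trivially on $\delta$ for most $n$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:constant}
Let $t_1,\dots,t_r$ come from a point of $\Conf_r(C)$. Suppose that $\sigma\in\Aut(C/C_0)$ satisfies $\sigma t_i=\alpha_it_i$, where $\alpha_i\in K'^\times$ and $\prod_i\alpha_i=1$. Then $\delta(\sigma\mid V(h))=0$.
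\end{lemma}

\begin{proof}
By Lemmas \ref{lem:residue} and \ref{lem:conn}, $\delta$ descends to $\Conf_{r-1}$. On a geometric fibre of any projection to $\Conf_{r-2}$, it becomes trivial when we delete the preimage of any one further point of $\Div$. Two such open subsets cover the fibre and have connected intersection, so it is trivial on the fibre. Repeating this argument shows that $\delta$ is constant.

Let $W_0\leq W_{K'}^r$ consist of the tuples whose images in $K'^\times$ have product $1$. The group $W_0\rtimes\mathfrak S_r$ acts on $\Conf_r$ without changing $h$. So it acts on $\delta$, through a continuous homomorphism to $\Lambda$. The element $(w,w^{-1},1,\dots,1)$ is conjugate to its inverse, and $|\Lambda|$ is odd, so this element acts trivially. The commutator of $(w,w^{-1},1,\dots)$ and $(w',1,w'^{-1},\dots)$ is $([w,w'],1,1,\dots)$. Hence these elements and their permutations generate a dense subgroup of $W_0$, and $W_0$ acts trivially. Finally, $\sigma$ moves the given point by an element of $W_0$, by \ref{F3}.
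\end{proof}

\subsection{A Global Character}
Take $b_1,\dots,b_r$ to be the $r$th roots of unity. Then \eqref{eq:inner} defines the $\Lambda$-cover $\cC\to\mathbb P^1$ over the number field $F'$, independently of $v$. Let $R$ be the set of $G$-torsors on $\cC_{\bar F}$ that are branched only above the $b_i$ and $\infty$, and are trivialized over $\bar F((u^{-1/e}))$ at each of the $m$ points above $\infty$. We weight them by $\prod_ie_\chi(g_i)$. The group $G^\Lambda\rtimes\Lambda$ acts on $R$, and the monodromy above $\infty$ is a map $R\to G^\Lambda$. The Galois group $\Gamma_{F'}$ acts on $R$ and preserves all this structure, because $\mu_e\subset F'$.

A \emph{crossed set} is a finite $G$-set $S$ with a map $S\to G$ that is equivariant for conjugation. For such a set put
\[V[S]=(S^\Lambda\times_{G^\Lambda}R)/G^\Lambda,\]
dividing each weight by the order of the stabilizer. Let $\Gamma_{F'}$ act through $R$, and define a character
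\[\kappa_S\colon\Gamma_{F'}\to\Lambda,\qquad\kappa_S(\sigma)=\delta(\sigma\mid V[S]).\]

\begin{lemma}\label{lem:kappa}
\begin{enumerate}[label=(\alph*)]
\item Every automorphism of $S$ has transfer zero on $V[S]$.
\item The character $\kappa_S$ depends only on the multiplicities modulo $\ell$ of the transitive crossed sets in $S$.
\item The character $\kappa_S$ is unramified outside $\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S$ contain the transitive crossed set $S_i$ with multiplicity $n_i$. Then $\Aut S=\prod_i\Aut(S_i)\wr\mathfrak S_{n_i}$, and $|\Aut S_i|$ divides $|G|$. So the abelianization of $\Aut S$ has order prime to $\ell$, which gives (a).

For a function $f$ from $\Lambda$ to the set of indices, let $V_f=(\prod_\beta S_{f(\beta)}\times_{G^\Lambda}R)/G^\Lambda$. Then
\[V[S]=\coprod_fV_f\times\prod_{\beta\in\Lambda}\{1,\dots,n_{f(\beta)}\}.\]
Let the stabilizer $\Lambda_f$ of $f$ have order $k$, and put $y=\prod_{\beta\in\Lambda/\Lambda_f}n_{f(\beta)}$. By Lemma \ref{lem:transfer}, the orbit of $f$ contributes $y^k\,\delta(\sigma\mid V_f)$ to $\kappa_S(\sigma)$, where $\delta(\sigma\mid V_f)\in\Lambda_f$. Since $y^k$ modulo $k$ depends only on $y$ modulo $\ell$, this gives (b).

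At a place outside $\Sigma$, the points $b_i$ and $\infty$ remain distinct, and the residue characteristic does not divide $|G\wr\Lambda|$. So inertia acts trivially on $R$ by Grothendieck's specialization theorem \cite[Expos\'e XIII]{SGA}. This gives (c).
\end{proof}

Let $S_0$ be the crossed set $G\times G$ with the commutator map, and put $\kappa_G=\kappa_{S_0}$. Define $\kappa_A$ in the same way, and let $\kappa=\kappa_G-\kappa_A$. Write $\rec_v$ for the local reciprocity map of $F'_v$.

\begin{proposition}\label{prop:local}
For each $v\in\Sigma$ we have $\kappa(\rec_v\zeta)=\pm\,\theta(V(h))\,\zeta$ in $\Lambda$. The sign depends only on conventions, and not on $v$.
\end{proposition}

\begin{proof}
Let $(t,t')\in\D^2(C)$ be a geometric point over a Gauss point centred at the origin, where $C$ is the completed algebraic closure of its residue field. The unit $\zeta\in K'$ acts on $\D$ by an isometry fixing $0$. So there is $\sigma\in\Aut(C/C_0)$ with $\sigma t=\zeta t$ and $\sigma t'=\zeta t'$. It fixes the zero $x'$ of $t$, and so acts on $\bar K\subset k(x')$ by some $\bar\sigma\in\Gamma_{K'}$. By \ref{F3}, the image of $\bar\sigma$ in $\Gamma_{K'}^{\rm ab}$ is $\rec_v\zeta^{\pm1}$.

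Use the degeneration \eqref{eq:cluster} with $\alpha=1$. Then $\sigma$ multiplies $t_i$ by $\zeta$ for $i<r$, and $t_r$ by $\zeta^{1-r}$. By Lemma \ref{lem:constant},
\begin{equation}\label{eq:zero}
\delta(\sigma\mid V(h))=0.
\end{equation}

We now compute the same element from the degeneration. Let $S_v$ be the crossed set of $G$-torsors on $X_C$ that are branched at $x$ and are trivialized over the local cover $(t/t')^{1/e}$. By Lemma \ref{lem:cluster}, the outer cover of $X_h$ consists of $m$ copies of the curve, and the inner cover is $\cC$. So Proposition \ref{prop:fusion} gives $V_G(h)=V[S_v]$ for most $\epsilon$.

The identification in Lemma \ref{lem:cluster} uses the solution $w=t$ of $\phi(w)=\phi(t)$, and $\sigma$ multiplies this solution by $\zeta$. On the other hand, $\sigma$ fixes the coordinate $u=t/\epsilon t'$. Therefore $\sigma$ acts on $V[S_v]$ as the product of the deck transformation $\zeta^{\pm1}$, an automorphism of $S_v$, and the action of $\bar\sigma$ on $R$. Lemmas \ref{lem:transfer}(a) and \ref{lem:kappa}(a) give
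\[\delta(\sigma\mid V_G(h))=\pm\,\theta(V_G(h))\,\zeta+\kappa_{S_v}(\bar\sigma).\]

We claim that $\kappa_{S_v}=\kappa_G$. Let $H\leq G$ and $H'=\mathrm C_G(H)$. The $H$-fixed points of $S_v$ are the trivialized $H'$-torsors. By Proposition \ref{prop:tqft}, the number of these with monodromy $g\in H'$ is
\[\sum_{\psi\in\Irr(H')}a_\psi(K,H')\,\lambda_\psi\,\psi(g).\]
The corresponding number for $S_0$ is $\sum_\psi\lambda_\psi\psi(g)$, and the two are congruent modulo $\ell$ by \eqref{eq:cong}. The multiplicities of the transitive crossed sets are obtained from these numbers by inverting a triangular matrix whose diagonal entries divide $|G|$. So the claim follows from Lemma \ref{lem:kappa}(b).

The same argument applies to $A$. Subtracting and using \eqref{eq:zero} completes the proof.
\end{proof}

\subsection{The Product Formula}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Artin reciprocity, the sum of the local values of $\kappa$ at $\zeta\in F'^\times$ over all places of $F'$ is zero. The infinite places are complex. At the finite places outside $\Sigma$, the character $\kappa$ is unramified and $\zeta$ is a unit. So only $\Sigma$ contributes, and Proposition \ref{prop:local} and \eqref{eq:theta} give
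\[\sum_{v\in\Sigma}\bigl(\Theta_m(a_v\lambda^r)-\Theta_m(a'_v\lambda^r)\bigr)\equiv0\pmod m.\]

The numbers $a_v$, $a_v'$ and $r$ do not depend on $m$. For $x\in\Z_\ell^\times$ with Teichm\"uller representative $\omega(x)$, we have $\Theta_m(x)\to(1-\ell^{-1})\,\omega(x)\log_\ell x$ as $m\to\infty$. Since $a_v\equiv a_v'\equiv1\pmod\ell$, it follows that $\sum_v\log_\ell(a_v/a'_v)=0$. The logarithm is injective on $1+\ell\Z_\ell$, and so
\[\prod_{v\in\Sigma}a_\chi(F_v,G)=\prod_{v\in\Sigma}a_1(F_v,A).\]

By Proposition \ref{prop:power}, each factor is a power of the residue characteristic of $v$. The fields $F_v$ above a given prime are isomorphic. Changing the identification of their roots of unity replaces $\chi$, and hence $a_\chi=N(e_\chi)$, by a Galois conjugate. So the factors above a given prime are equal. Comparing $p$-parts and using \eqref{eq:A}, we obtain
\[a_\chi(F_v,G)=p^{[F_v:\Q_p]\,d(\chi)}\qquad\text{for }v\mid p\mid|G|.\]

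Now let $K$ be any finite extension of $\Q_p$ containing $\mu_e$. Pass to a common Galois extension of $K$ and $F_v$. Corollary \ref{cor:mult} and the positivity of $a_\chi(K,G)$ give $a_\chi(K,G)=p^{[K:\Q_p]d(\chi)}$. If $p\nmid|G|$, this equality is already part of Proposition \ref{prop:power}.

Finally, for arbitrary $K$ and $\chi\in\Irr_K(G)$, define $\varepsilon_K(\chi)$ by
\[a_\chi(K,G)=\varepsilon_K(\chi)\,p^{[K:\Q_p]\,d(\chi)}.\]
Corollary \ref{cor:mult} gives the stated behaviour under field extension. Applied to $K(\mu_e)/K$, it shows that $\varepsilon_K(\chi)$ is a root of unity. The counting formula is \eqref{eq:sum}.
\end{proof}

By Section \ref{sec:red}, this also proves Theorems \ref{thm:MN} and \ref{thm:Dade}.

\end{document}
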